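\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bfD}{\mathbf D}
\newcommand{\e}{\varepsilon}
\newcommand{\dg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thrm}{Theorem}
\newtheorem{coro}[thrm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{TAdef}{TA}
\numberwithin{equation}{section}

\title{All isomorphisms between stable coronas are trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L40, 46L05, 03E75, 03E65}

\begin{document}

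\begin{abstract}
We prove in ZFC that the Calkin algebra of a nonseparable Hilbert space has only
inner automorphisms. This answers a question of Farah, McKenney and Schimmerling.
More generally, for separable C*-algebras $A$ and $B$, every isomorphism between
the coronas of $A\otimes\cK(H)$ and $B\otimes\cK(H)$ is induced, up to an inner
automorphism, by an isomorphism of these algebras. This holds in ZFC for
nonseparable $H$ and follows from Todorcevic's Axiom alone for separable $H$. In
the latter case we also describe all *-homomorphisms between the coronas.
\end{abstract}

\maketitle

Let $H$ be a complex Hilbert space of arbitrary infinite dimension. The
\emph{corona} of a C*-algebra $C$ is the quotient $\cQ(C)=\cM(C)/C$ of its
multiplier algebra, so that the Calkin algebra $\cB(H)/\cK(H)$ is the corona of the
compact operators. For separable $H$, Brown, Douglas and Fillmore (\cite{BDF})
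asked whether the Calkin algebra has an outer automorphism. The answer is positive
under the Continuum Hypothesis (Phillips--Weaver, \cite{PW}) and negative under
Todorcevic's Axiom, TA (Farah, \cite{Fa}). We extend Farah's theorem to all
dimensions and to all separable coefficient algebras. An isomorphism
$\alpha\colon C\to C'$ induces an isomorphism of coronas, denoted $\dot\alpha$.

\begin{thrm}\label{T.main}
Let $A$ and $B$ be separable C*-algebras. Assume that $H$ is nonseparable or that
TA holds. Then every isomorphism
\[
\Phi\colon\cQ(A\otimes\cK(H))\to\cQ(B\otimes\cK(H))
\]
has the form $\Ad u\circ\dot\alpha$ for an isomorphism
$\alpha\colon A\otimes\cK(H)\to B\otimes\cK(H)$ and a unitary
$u\in\cQ(B\otimes\cK(H))$.
\end{thrm}

Since every automorphism of $\cK(H)$ is spatial, the case $A=B=\bbC$ gives the
following.

\begin{coro}\label{C.Calkin}
In ZFC, all automorphisms of the Calkin algebra of a nonseparable Hilbert space are
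inner. Under TA the same is true in every infinite dimension.
\end{coro}

For nonseparable $H$ this conclusion was known from the Proper Forcing Axiom, and
in dimension $\aleph_1$ from TA together with Martin's Axiom (\cite{FaAll}).
Whether it can consistently fail was left open by Farah, McKenney and Schimmerling
(\cite[\S1]{FMS}). They proved that if $\kappa=\dim H$ is regular and uncountable
and $2^\kappa=\kappa^+$, then the quotient of $\cB(H)$ by its maximal ideal has
outer automorphisms. No other quotient can have them.

\begin{thrm}\label{T.ideals}
If $I$ is a proper closed ideal of $\cB(H)$ other than the maximal one, then all
automorphisms of $\cB(H)/I$ are inner.
\end{thrm}

For separable $H$, Theorem~\ref{T.main} settles the stable case of the questions of
Elliott and Ng recorded in \cite[\S8]{Fa}. In particular, TA implies that a
separable stable C*-algebra is determined by its corona. The theorem fails for
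separable $H$ under the Continuum Hypothesis (Coskey--Farah, \cite{CF}). The
closest earlier result is due to Vignati (\cite{Vi}, building on \cite{MV}): TA and
$\mathrm{MA}_{\aleph_1}$ imply that every isomorphism between coronas of separable
C*-algebras has a Borel graph. The passage from a Borel graph to an algebraic
description has relied on Ulam stability. It has been carried out for special
classes of algebras, and by Alekseev--Farah--Thom it fails in general (see
\cite{AFT} and the survey \cite{FGVV}). For stable algebras we shall need neither
Ulam stability nor Martin's Axiom. We shall not need bijectivity either.

\begin{thrm}\label{T.hom}
Assume TA. Let $C$ and $C'$ be separable C*-algebras, with $C$ stable, and let
$\Phi\colon\cQ(C)\to\cQ(C')$ be a *-homomorphism. Then $\Phi=\Ad w\circ\dot\alpha$,
where $r\in\cM(C')$ is a projection, $\alpha\colon C\to rC'r$ is a nondegenerate
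*-homomorphism, and $w\in\cQ(C')$ satisfies $w^*w=r+C'$.
\end{thrm}

The case $C=C'=\cK(\ell_2)$ is Vaccaro's description of the endomorphisms of the
Calkin algebra (\cite{Va}). A lifting principle for *-homomorphisms between general
coronas was derived from TA and Martin's Axiom by Vignati and Yilmaz (\cite{VY}).

\subsection{Terminology and notation}
Throughout, $M=\cM(C)$ and $N=\cM(C')$. Every quotient map is denoted by $\pi$, the
unit ball of $C$ by $C_{\leq1}$, and $\Ad w(x)=wxw^*$. Infinite sums in multiplier
algebras are taken in the strict topology. Limits of sequences are norm limits
unless stated otherwise. A nondegenerate *-homomorphism $\alpha\colon C\to rC'r$
extends uniquely to a unital *-homomorphism $\alpha\colon M\to rNr=\cM(rC'r)$. The
extension is strictly continuous on bounded sets and induces
$\dot\alpha\colon\cQ(C)\to\cQ(C')$. For multipliers and Hilbert modules we refer to
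\cite{La}.

A \emph{Cuntz family} in $M$ is an infinite family $(s_i)$ of isometries with
$\sum_is_is_i^*=1$. If $C$ is stable then there is one indexed by $\bbN$. Given a
Cuntz family, a bounded family $y=(y_i)$ in $M$, and $x\in M$, put
\[
\textstyle\dg y=\sum_is_iy_is_i^*,\qquad\delta(x)=\sum_is_ixs_i^*.
\]
If the index set is $\bbN$ then $ks_n\to0$ for all $k\in C$. Hence $\dg y\in C$ if
and only if all $y_n$ belong to $C$ and $y_n\to0$. In particular,
\begin{equation}\label{E.delta}
\delta(x)\in C\text{ implies }x=0.
\end{equation}
For a permutation $\tau$ of $\bbN$ let $u_\tau$ be the unitary
$\sum_ns_{\tau(n)}s_n^*$.

\subsubsection*{An outline of the proof of Theorem~\ref{T.main}}
By \eqref{E.delta}, the corona of a stable algebra contains a faithful copy of the
multiplier algebra. We recover $\alpha$ from the action of $\Phi$ on this copy, an
approach suggested by the Johnson--Parrott theorem (\cite{JP}).

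The nonseparable case is treated in \S\ref{S.nonsep}. There we show that $\Phi$
matches the two copies outside a small set of coordinates. If it did not,
uncountably many witnesses could be added up to a single operator, whose error term
would have too small a support to account for all of them.

The separable case has two stages, as in \cite{Fa}. In \S\ref{S.analytic} we assume
that $\Phi$ has an analytic graph on the elements $\dg a$ with all $a_n\in C$.
Fourier coefficients on $\{\pm1\}^{\bbN}$ are used to split $\Phi$ into a sequence
of maps from $C_{\leq1}$ to $C'$. The unitaries $u_\tau$ force a subsequence of
these maps to converge uniformly, after conjugation, and the limit is $\alpha$.
Haar averaging of approximate representations is familiar from \cite{Ka}, and
coordinatewise liftings from \cite{Fa,MV,DFV}. The use of reindexing to obtain
convergence resembles Gabe's intertwining argument in \cite{Ga}. In \S\ref{S.TA} we
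deduce the analyticity assumption from TA. That section adapts \cite[\S7]{Fa} (see
also \cite[Chapter~17]{FaBook}), whose coloring goes back to Velickovic
(\cite{Ve}), to products of noncompact spaces.

\section{The toolbox}

\subsection{Descriptive set theory}
If $C'$ is separable then $N_{\leq1}$ is Polish in the strict topology. On bounded
sets the algebraic operations are strictly continuous and the norm is lower
semicontinuous. The function $x\mapsto\|\pi(x)\|$ is Borel, being the infimum of
$\|(1-e)x\|$ over a countable approximate unit. We use the following facts about
Polish spaces $Y$ and $Z$; the numbers refer to \cite{Ke}.
\begin{itemize}
\item (Jankov--von Neumann, 18.1.) Every analytic subset of $Y\times Z$ is
uniformized by a function measurable with respect to the $\sigma$-algebra generated
by the analytic sets. Such a function is Baire-measurable and universally
measurable.
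\item (8.38.) A Baire-measurable function from $Y$ to $Z$ has a continuous
restriction to a dense $G_\delta$ set.
\item (Kuratowski--Ulam, 8.41.) If $R\subseteq Y\times Z$ is comeager, then so is
the section $R_y$ for comeager many $y$.
\item (Montgomery--Novikov, 16.1.) If $R\subseteq Y\times Z$ is Borel and
$U\subseteq Z$ is open, then $\{y\mid R_y\text{ is comeager in }U\}$ is Borel.
\end{itemize}

\subsection{Todorcevic's axiom}
This is the Open Coloring Axiom of \cite{To}. It is used only in
Lemma~\ref{L.TA}. A set is \emph{$K$-homogeneous} if all of its two-element subsets
belong to $K$.

\begin{TAdef}
Suppose that the two-element subsets of a separable metric space $\cX$ are
partitioned into $K_0$ and $K_1$, and that $K_0$ is open when viewed as a symmetric
subset of $\cX^2$. If no uncountable subset of $\cX$ is $K_0$-homogeneous, then
$\cX$ is a countable union of $K_1$-homogeneous sets.
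\end{TAdef}

\subsection{Corners}
As in \cite[Lemma~4.1]{Fa}, it is enough to understand $\Phi$ on one corner.

\begin{lemma}\label{L.corner}
Let $C$ and $C'$ be stable and let $\Phi\colon\cQ(C)\to\cQ(C')$ be an isomorphism.
Assume that $s\in M$ is an isometry, $r\in N$ is a projection, and
$\theta\colon C\to rC'r$ is a nondegenerate *-homomorphism such that
\[
\pi\theta(y)=\Phi\pi(sys^*)\qquad\text{for all }y\in M.
\]
Then $\Phi=\Ad u\circ\dot\alpha$ for a unitary $u$ and an isomorphism
$\alpha\colon C\to C'$.
\end{lemma}

\begin{proof}
Note that $\theta(y)\in C'$ if and only if $y\in C$. Fix Cuntz families $(s_n)$ in
$M$ and $(t_n)$ in $N$. Then $(\theta(s_n))$ is a Cuntz family in $rNr$. For
$z\in rNr$ write $\delta_\theta(z)=\sum_n\theta(s_n)z\theta(s_n)^*$.

If $\theta(y)=0$ then $\theta(\delta(y))=\delta_\theta(\theta(y))=0$, so
$\delta(y)\in C$ and $y=0$. If $z\in rNr$ then, $\Phi$ being onto,
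$\delta_\theta(z)=\theta(x)+k$ for some $x\in M$ and $k\in rC'r$. Thus
\[
z-\theta(s_n^*xs_n)=\theta(s_n)^*k\theta(s_n)\to0,
\]
and $z$ belongs to the range of $\theta$, which is closed. So $\theta$ is an
isomorphism of $M$ onto $rNr$ and it maps $C$ onto $rC'r$.

Let $x$ lift $\Phi\pi(s)$. Then $x^*rx-1\in C'$, so $t_n^*x^*rxt_n$ is invertible
for large $n$. The polar decomposition of $rxt_n$ gives an isometry $v\in N$ with
$vv^*\leq r$. Hence each of the Hilbert $C'$-modules $E=rC'$ and $C'$ is isomorphic
to an orthogonal summand of the other. The Cuntz families show that each is
isomorphic to the sum of countably many copies of itself. We can therefore apply
Pe\l czy\'nski's decomposition method. Writing $E\cong C'\oplus F$, we get
$E\cong(C')^\infty\oplus F^\infty\cong C'\oplus E$, and symmetrically
$C'\cong C'\oplus E$. So there is an isometry $w\in N$ with $ww^*=r$. Take
$\alpha=\Ad w^*\circ\theta$ and $u=\Phi\pi(s)^*\pi(w)$.
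\end{proof}

\section{Nonseparable Hilbert spaces}\label{S.nonsep}

In this section $H=\ell_2(X)$, $\lambda<|X|$ is an infinite cardinal,
$C=A\otimes\cK(H)$ and $C'=B\otimes\cK(H)$. We treat two cases together.
\begin{enumerate}
\item[(I)] $A$ and $B$ are nonzero and $\sigma$-unital, $\lambda=\aleph_0$, $I=C$
and $I'=C'$.
\item[(II)] $A=B=\bbC$ and $I=I'=\cK_\lambda$, the norm closure of the set of
operators of rank less than $\lambda$.
\end{enumerate}
Here the rank is the dimension of the closure of the range. By the theorem of
Gramsch and Luft (\cite{Gr,Lu}), the nonzero proper closed ideals of $\cB(H)$ are
exactly the $\cK_\mu$ with $\aleph_0\leq\mu\leq\dim H$.

For $S\subseteq X$ let $P_S$ be the projection, in $M$ or in $N$, that corresponds
to $\ell_2(S)$. An element $x$ is \emph{supported on $S$} if $x=P_SxP_S$. A set is
\emph{small} if it has at most $\lambda$ elements. Fix an isomorphism
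$\Phi\colon M/I\to N/I'$.

\begin{prop}\label{P.nonsep}
There are a small $S\subseteq X$, a projection $r\in N$, and an isomorphism
$\theta\colon P_{X\setminus S}MP_{X\setminus S}\to rNr$ such that
$\pi\theta(y)=\Phi\pi(y)$ for all $y$ in its domain.
\end{prop}

Let $J\subseteq M$ and $J'\subseteq N$ consist of the elements supported on small
sets. They are C*-subalgebras, they include $I$ and $I'$ respectively, and they are
closed under strictly convergent sums of at most $\lambda$ terms. The next lemma
applies equally to $N$.

\begin{lemma}\label{L.small}
Let $(s_i)_{i<\lambda}$ be a Cuntz family in $M$.
\begin{enumerate}
\item Given at most $\lambda$ elements of $M$, every small set is included in a
small $S$ such that $P_S$ commutes with all of them. In particular, $J$ is an
ideal.
\item If $s_i^*x\in J$ for all $i$, then $x\in J$.
\item If $S$ is small then $\delta(P_S)\in J$. For every $x\in J$ there is a small
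$S$ with $\delta(P_S)x=x=x\delta(P_S)$.
\item If $\delta(y)\in I$ then $y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x\in M$ and $\xi\in X$, and let $h$ be strictly positive in
$P_{\{\xi\}}CP_{\{\xi\}}\cong A$. Then $xh\in C$ is supported on a countable set
$T$. Since $h^{1/n}\to P_{\{\xi\}}$ strictly, $(1-P_T)xP_{\{\xi\}}=0$. Close the
given set under the assignments $\xi\mapsto T$ associated with the given elements
and their adjoints.

(2) We have $x=\sum_is_is_i^*x$.

(3) The first assertion holds since $J$ is an ideal closed under sums of $\lambda$
terms. For the second, let $S$ support all $s_i^*x$ and all $xs_i$.

(4) In case (I) this is \eqref{E.delta}. In case (II), suppose that $\eta$ is a
unit vector and $\|y\eta\|=c>0$. On the $\lambda$-dimensional space spanned by the
$s_i\eta$, the operator $\delta(y)$ is $c$ times an isometry. An operator of rank
less than $\lambda$ vanishes at some unit vector of this space. So $\delta(y)$ has
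distance at least $c$ from $I$.
\end{proof}

A bijection between $\lambda\times X$ and $X$ gives a Cuntz family
$(s_i)_{i<\lambda}$ in $M$, which we now fix.

\begin{lemma}\label{L.family}
We have $\Phi[J/I]=J'/I'$, and there is a Cuntz family $(t_i)_{i<\lambda}$ in $N$
such that $\Phi\pi(s_i)-\pi(t_i)\in J'/I'$ for all $i$.
\end{lemma}

\begin{proof}
Let $g_i\in N$ lift $\Phi\pi(s_i)$. By Lemma~\ref{L.small}(2),
\begin{equation}\label{E.ann}
\text{if $c\in N$ and $g_i^*c\in I'$ for all $i$, then }\Phi^{-1}\pi(c)\in J/I.
\end{equation}
Call $T\subseteq X$ \emph{reducing} if $P_T$ commutes with all $g_i$. Fix a small
reducing $T_0$ that supports all $g_i^*g_i-1$ and all $g_i^*g_j$ with $i\neq j$.
The elements
\[
\textstyle f_F=\sum_{i\in F}g_ig_i^*P_{X\setminus T_0},\qquad
F\subseteq\lambda\text{ finite},
\]
form an increasing net of projections.

\begin{claim}
There is a small reducing $T_1\supseteq T_0$ such that the net
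$f_FP_{X\setminus T_1}$ converges strictly.
\end{claim}

\begin{proof}
In case (II) take $T_1=T_0$, since increasing nets of projections in $\cB(H)$
converge strictly. Suppose that the claim fails in case (I). By recursion on
$\xi<\omega_1$ we obtain countably infinite reducing sets $T^\xi$, disjoint from
each other and from $T_0$, and $k_\xi=P_{T^\xi}k_\xi\in C'$ such that
$(f_Fk_\xi)_F$ is not Cauchy. For each $\xi$ choose pairwise disjoint finite sets
$F^\xi_m\subseteq\bbN$, $m\in\bbN$, with
\begin{equation}\label{E.bad}
\inf_m\|f_{F^\xi_m}k_\xi\|>0.
\end{equation}
Let $h_\xi$ be strictly positive in $P_{T^\xi}C'P_{T^\xi}$. An injection of $T^\xi$
into itself whose range misses a large enough finite set induces a partial isometry
$z_{\xi m}$, supported on $T^\xi$, such that
\[
\textstyle z_{\xi m}^*z_{\xi m}=P_{T^\xi}\qquad\text{and}\qquad
\sum_{n\in F^\xi_m}\|z_{\xi m}^*g_n^*h_\xi\|<2^{-m}.
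\]
The elements $b_{\xi m}=\sum_{n\in F^\xi_m}g_nz_{\xi m}^*g_n^*$ are contractions
supported on $T^\xi$, and $\lim_mb_{\xi m}h_\xi=0$. Therefore $\lim_mb_{\xi m}k=0$
for all $k\in C'$.

Let $a_n$ be the sum of all $z_{\xi m}$ with $n\in F^\xi_m$. The summands have
disjoint supports, so $a_n$ is a contraction in $N$. Choose contractions $y_n\in M$
with $\Phi\pi(y_n)=\pi(a_n)$, and let $x$ lift $\Phi\pi(\dg y)$. Since
$s_n^*\dg y=y_ns_n^*$, all $g_n^*x-a_ng_n^*$ belong to $C'$. Some $T^\xi$ is
disjoint from a countable set that supports all of these elements. For this $\xi$
and $n\in F^\xi_m$ we have $P_{T^\xi}g_n^*x=z_{\xi m}g_n^*$, and hence
$b_{\xi m}x=f_{F^\xi_m}P_{T^\xi}$. Thus $f_{F^\xi_m}k_\xi=b_{\xi m}xk_\xi\to0$,
contradicting \eqref{E.bad}.
\end{proof}

We now prove $\Phi[J/I]=J'/I'$. In case (II) this holds because
$J=\cK_{\lambda^+}$ is the least closed ideal that properly includes $I$. In case
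(I) fix a countably infinite reducing $T$ disjoint from $T_1$, and positive
$h_n\in P_TC'P_T$ with $\sum_nh_n^2=P_T$. The finite sums
$c_F=\sum_{n\in F}g_nh_n$ satisfy $c_F^*c_F=\sum_{n\in F}h_n^2$ and
$c_F=f_FP_Tc_F$. By the claim, $c=\sum_ng_nh_n$ converges strictly. We have
$c^*c=P_T$ and $g_n^*c=h_n\in I'$, so $\Phi^{-1}\pi(P_T)\in J/I$ by \eqref{E.ann}.
Since $P_T$ generates the ideal $J'$, this gives $\Phi^{-1}[J'/I']\subseteq J/I$.
The same argument applied to $\Phi^{-1}$ gives the other inclusion.

In both cases let $e$ be the strict limit of $(1-f_F)P_{X\setminus T_1}$. Then
$g_i^*e=0$ for all $i$, so $e\in J'$ by \eqref{E.ann} and the previous paragraph.
Choose a reducing $T_2\supseteq T_1$ of cardinality $\lambda$ that supports $e$.
The $g_iP_{X\setminus T_2}$ form a Cuntz family in the corner of $N$ cut out by
$P_{X\setminus T_2}$. A bijection between $\lambda\times T_2$ and $T_2$ gives a
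Cuntz family $(t_i')$ in $P_{T_2}NP_{T_2}$. Put $t_i=g_iP_{X\setminus T_2}+t_i'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.nonsep}]
With $(t_i)$ as in Lemma~\ref{L.family} let $\delta'(z)=\sum_it_izt_i^*$. By
Lemma~\ref{L.small}(4),
\[
\Delta=\Phi\pi\delta\colon M\to N/I'\qquad\text{and}\qquad
\Delta'=\pi\delta'\colon N\to N/I'
\]
are injective unital *-homomorphisms. Write $p(S)=\Delta(P_S)$ and
$q(S)=\Delta'(P_S)$. We have the following.
\begin{enumerate}
\item[(a)] If $\Phi\pi(y)=\pi(z)$ then $\Delta(y)-\Delta'(z)\in J'/I'$.
\item[(b)] If $S$ is small then $p(S)$ and $q(S)$ belong to $J'/I'$. For each
$d\in J'/I'$ there is a small $S$ such that $p(S)$ and $q(S)$ both act on $d$ as a
unit.
\end{enumerate}
For (a), let $x$ lift $\Delta(y)$. Modulo $J'$, the element $t_i^*xt_j$ equals $z$
if $i=j$ and $0$ otherwise. So all $t_i^*(x-\delta'(z))t_j$ belong to $J'$, and two
applications of Lemma~\ref{L.small}(2) give $x-\delta'(z)\in J'$. Clause (b)
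follows from Lemma~\ref{L.small}(3) and Lemma~\ref{L.family}.

\begin{claim}\label{C.key}
There is a small $S$ such that $\Delta(y)\in\Delta'[N]$ for all $y\in M$ supported
on $X\setminus S$.
\end{claim}

\begin{proof}
We first find $S$ that works for all $y\in J$. Suppose there is none. Using (b),
construct an increasing sequence of small sets $S_\xi$ and contractions $y_\xi$,
for $\xi<\lambda^+$, such that $y_\xi$ is supported on $S_{\xi+1}\setminus S_\xi$
and
\[
p(S_\xi)\leq q(S_{\xi+1}),\qquad q(S_\xi)\leq p(S_{\xi+1}),\qquad
\Delta(y_\xi)\notin\Delta'[N].
\]
From now on $\xi$ ranges over the limit ordinals below $\lambda^+$. Let
$y=\sum_\xi y_{\xi+2}$ and $R_\xi=S_{\xi+4}\setminus S_{\xi+1}$. The chain
\[
p(S_\xi)\leq q(S_{\xi+1})\leq p(S_{\xi+2})\leq p(S_{\xi+3})\leq q(S_{\xi+4})\leq
p(S_{\xi+5})
\]
gives $p(S_{\xi+3}\setminus S_{\xi+2})\leq q(R_\xi)\leq p(S_{\xi+5}\setminus
S_\xi)$. Since $P_{S_{\xi+5}\setminus S_\xi}y=y_{\xi+2}$, it follows that
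\[
q(R_\xi)\Delta(y)=\Delta(y_{\xi+2}).
\]
By (a) and (b) we can write $\Delta(y)=\Delta'(z)+d$, where $d=q(T)d$ for a small
$T$. There are $\lambda^+$ pairwise disjoint sets $R_\xi$, so one of them misses
$T$. For this $\xi$ we get $\Delta(y_{\xi+2})=\Delta'(P_{R_\xi}z)$, a
contradiction.

Let $S$ work for all elements of $J$, and let $y\in M$ be supported on
$X\setminus S$. Write $\Delta(y)=\Delta'(z)+d$ with $d=q(T)d$ as above, and choose
a small $S'$ with $q(T)\leq p(S')$. Then
\[
\Delta(y)=q(T)\Delta(P_{S'}y)+(1-q(T))\Delta'(z).
\]
The element $P_{S'}y$ belongs to $J$ and is supported on $X\setminus S$. So the
right-hand side belongs to $\Delta'[N]$.
\end{proof}

The proof of Claim~\ref{C.key} used only (a) and (b), which are symmetric in
$\Delta$ and $\Delta'$. So there is a small $T$ such that $\Delta'(z)\in\Delta[M]$
for all $z$ supported on $X\setminus T$. Enlarge $T$ so that
$d=\Phi\pi(s_0)-\pi(t_0)$ satisfies $q(T)d=d$. Take $S$ as in Claim~\ref{C.key},
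enlarged so that $q(T)\leq p(S)$, and put $P=P_{X\setminus S}$.

Let $\theta=(\Delta')^{-1}\Delta$ on $PMP$ and let $r=\theta(P)$. Then $\theta$ is
an injective *-homomorphism into $rNr$. Since $\Delta'(r)=1-p(S)\leq1-q(T)$, we
have $r\leq P_{X\setminus T}$. Hence for every $z\in rNr$ there is $y\in M$ with
$\Delta'(z)=\Delta(y)$, and then $z=\theta(PyP)$. So $\theta$ is onto $rNr$.
Finally, for $y\in PMP$ we have $\Delta(y)d=0=d^*\Delta(y)$, and therefore
\[
\Phi\pi(y)=\Phi\pi(s_0)^*\Delta(y)\Phi\pi(s_0)
=\pi(t_0)^*\Delta'(\theta(y))\pi(t_0)=\pi\theta(y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.ideals}, and of Theorem~\ref{T.main} for
nonseparable $H$]
Take $S$, $r$ and $\theta$ from Proposition~\ref{P.nonsep}. As
$|X\setminus S|=|X|$, there is an isometry $s\in M$ with $ss^*=P_{X\setminus S}$.
Then $\theta\circ\Ad s$ is an isomorphism of $M$ onto $rNr$. In case (I) it maps
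$C$ onto $rC'r$, and Lemma~\ref{L.corner} applies. In case (II) it is an
isomorphism of $\cB(H)$ onto $\cB(rH)$, so it equals $\Ad w$ for an isometry $w$
with $ww^*=r$. The unitary $\Phi\pi(s)^*\pi(w)$ then implements $\Phi$. The
remaining case $I=0$ of Theorem~\ref{T.ideals} is classical, and
Theorem~\ref{T.main} is obvious if $A$ or $B$ is zero.
\end{proof}

\section{Homomorphisms with analytic graphs are trivial}\label{S.analytic}

In this section and the next, $C$ and $C'$ are separable, $C$ is stable,
$(s_n)_{n\in\bbN}$ is a Cuntz family in $M$, and $\Phi\colon\cQ(C)\to\cQ(C')$ is a
*-homomorphism. Fix any map $\Psi\colon M\to N$ such that $\pi\Psi=\Phi\pi$ and
$\|\Psi(x)\|\leq\|x\|$ for all $x$. For a bounded sequence $y$ in $M$ write
$\Psi\dg y$ for $\Psi(\dg y)$ and $\Theta(y)$ for $\Phi\pi(\dg y)$. Let
\[
\Gamma=\{(a,b)\in(C_{\leq1})^{\bbN}\times N_{\leq1}\mid\pi(b)=\Theta(a)\},
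\]
where $(C_{\leq1})^{\bbN}$ carries the product of the norm topologies. Fix also a
countable norm-dense $D\subseteq C_{\leq1}$ containing $0$, and give $D$ the
\emph{discrete} topology. The following is a theorem of ZFC.

\begin{thm}\label{T.analytic}
Assume $\Gamma$ is analytic. Then there are an isometry $s\in M$, a projection
$r\in N$, and a nondegenerate *-homomorphism $\alpha\colon C\to rC'r$ such that
$\pi\alpha(y)=\Phi\pi(sys^*)$ for all $y\in M$.
\end{thm}

For the rest of this section we assume that $\Gamma$ is analytic.

\subsection{Averaging}
Let $G=\{\pm1\}^{\bbN}$, with its Haar measure. We regard its elements as scalar
sequences in $M$. Suppose $f\colon G\to N$ is bounded and Haar-measurable with
respect to the strict topology. Since $C'$ is separable, the functions $f(\cdot)k$
and $kf(\cdot)$ are Bochner integrable for $k\in C'$, and their integrals define a
multiplier $\int f\in N$. If the values of $f$ lie in $C'$, then multiplying by a
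countable approximate unit shows that $f$ itself is Bochner integrable. In this
case
\begin{equation}\label{E.RL}
\int f(g)\,dg\in C'\qquad\text{and}\qquad\lim_n\int g(n)f(g)\,dg=0.
\end{equation}
The second assertion holds because the functions that depend on finitely many
coordinates are dense in $L^1(G,C')$.

Fix an approximate unit $(e_i)$ of $C$ consisting of positive contractions, with
$e_0=0$ and $e_{i+1}e_i=e_i$. Let $h_i=(e_{i+1}-e_i)^{1/2}$, fix a bijection
$\nu\colon\bbN^2\to\bbN$, and put
\[
\textstyle W=\sum_{n,i}s_{\nu(n,i)}h_is_n^*.
\]
Since $\sum_{n,i}s_nh_i^2s_n^*=1=\sum_ms_ms_m^*$, the sum converges strictly to an
isometry. For every bounded sequence $y$ we have
\begin{equation}\label{E.W}
\textstyle W^*\dg yW=\sum_ns_n\bigl(\sum_ih_iy_{\nu(n,i)}h_i\bigr)s_n^*.
\end{equation}

\begin{lemma}\label{L.rho}
There is a strictly continuous $\rho\colon G\to N_{\leq1}$ with self-adjoint values
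such that $\pi\rho(g)=\Theta(g)$ for all $g$.
\end{lemma}

\begin{proof}
Define a continuous map $a\colon G\to(C_{\leq1})^{\bbN}$ by
$a(g)_{\nu(n,i)}=g(n)e_{i+2}$. By \eqref{E.W}, $W^*\dg{a(g)}W=\dg g$. The
Jankov--von Neumann theorem gives a Haar-measurable $b\colon G\to N_{\leq1}$ with
$(a(g),b(g))\in\Gamma$ for all $g$. The real part $\rho_0(g)$ of
$\Psi(W)^*b(g)\Psi(W)$ lifts $\Theta(g)$. Let
\[
\rho(g)=\int\rho_0(h)\rho_0(hg)\,dh.
\]
The integrand differs from $\rho_0(g)$ by an element of $C'$, so
$\pi\rho(g)=\Theta(g)$ by \eqref{E.RL}. The substitution $h\mapsto hg$ shows that
$\rho(g)$ is self-adjoint. For $k\in C'$ the map $g\mapsto\rho(g)k$ is
norm-continuous, because translation is continuous in $L^1(G,C')$.
\end{proof}

\begin{lemma}\label{L.r}
There are projections $r_n\in N$ with the following properties.
\begin{enumerate}
\item[(R1)] $\pi(r_n)=\Phi\pi(s_ns_n^*)$ for all but finitely many $n$, and $r_n=0$
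for the remaining $n$.
\item[(R2)] $kr_n\to0$ and $r_nk\to0$ for all $k\in C'$.
\item[(R3)] $\Psi(1)r_n-r_n\to0$. If bounded sequences $y$ and $y'$ in $M$ agree on
an infinite set $S$, then $(\Psi\dg y-\Psi\dg{y'})r_n\to0$ along $S$.
\item[(R4)] $\Psi\dg yr_n-r_n\Psi\dg y\to0$ for every bounded sequence $y$ in $M$.
\item[(R5)] $\Psi(u_\tau)r_n-r_{\tau(n)}\Psi(u_\tau)\to0$ for every involution
$\tau$ of $\bbN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_n=\int g(n)\rho(g)\,dg$. We first check (R2)--(R5) with $b_n$ in place of
$r_n$. For (R2), apply \eqref{E.RL} to $k\rho(g)$ and $\rho(g)k$. For (R4), apply
it to the commutator of $\Psi\dg y$ and $\rho(g)$. For (R5), apply it to
$\Psi(u_\tau)\rho(g)-\rho(g\circ\tau)\Psi(u_\tau)$. This function has values in
$C'$ since $u_\tau\dg g=\dg{g\circ\tau}u_\tau$, and
$\int g(n)\rho(g\circ\tau)\,dg=b_{\tau(n)}$.

For $h\in G$ the invariance of the measure gives
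\begin{equation}\label{E.eigen}
\rho(h)b_n-h(n)b_n=\int g(n)\bigl(\rho(h)\rho(g)-\rho(hg)\bigr)\,dg.
\end{equation}
By \eqref{E.RL}, this element belongs to $C'$ and tends to $0$ as $n\to\infty$. The
case $h=1$, together with (R2), is the first part of (R3). For the second part let
$h$ equal $1$ exactly on $S$. Then $(\Psi\dg y-\Psi\dg{y'})(\rho(1)+\rho(h))\in C'$
and $(\rho(1)+\rho(h))b_n-2b_n\to0$ along $S$, so (R2) applies.

Fix $n$ and let $p=\Phi\pi(s_ns_n^*)$. If $h$ equals $1$ only at $n$ then
$2p=\Theta(1)+\Theta(h)$, so $p\pi(b_n)=\pi(b_n)$ by \eqref{E.eigen}. If $x$ lifts
$p$ then $x\rho(g)-g(n)x\in C'$ for all $g$. Multiplying by $g(n)$ and integrating
gives $xb_n-x\in C'$. Hence $\pi(b_n)=p\pi(b_n)=p$.

By \eqref{E.eigen} and the dominated convergence theorem,
\[
b_n^2-b_n=\int h(n)\bigl(\rho(h)b_n-h(n)b_n\bigr)\,dh\to0.
\]
If $\|b_n^2-b_n\|<1/4$, let $r_n\in N$ be the spectral projection of the
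self-adjoint element $b_n$ for $(1/2,\infty)$. Otherwise let $r_n=0$. Then (R1)
holds and $r_n-b_n\to0$.
\end{proof}

\subsection{Coordinate maps}

\begin{lemma}\label{L.phi}
There are functions $\varphi_n\colon C_{\leq1}\to(r_nC'r_n)_{\leq1}$ such that
\[
r_n\Psi\dg ar_n-\varphi_n(a_n)\to0\qquad\text{for all }a\in(C_{\leq1})^{\bbN}.
\]
\end{lemma}

\begin{proof}
By the Jankov--von Neumann theorem there are a dense $G_\delta$ set
$Y\subseteq D^{\bbN}$ and a continuous $F\colon Y\to N_{\leq1}$ with
$\pi F(a)=\Theta(a)$. By (R1), $f_n(a)=r_nF(a)r_n$ belongs to $C'$. Fix $\e>0$. The
sets
\[
\{(a,a')\in Y^2\mid\|f_n(a)-f_n(a')\|\leq\e\text{ whenever $n\geq m$ and
}a_n=a_n'\}
\]
are closed in $Y^2$, and they cover $Y^2$ by (R2) and (R3). By the Baire Category
Theorem, for some $m$ the $m$-th set includes $(U\cap Y)\times(U'\cap Y)$ for
nonempty basic open sets $U$ and $U'$. Increasing $m$, we may assume that $U$ and
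$U'$ restrict only coordinates below $m$.

For $n\geq m$ and $c\in D$ choose $a'\in U'\cap Y$ with $a_n'=c$, and let
$\varphi^\e_n(c)=f_n(a')$. For $n<m$ let $\varphi^\e_n=0$. Then
$\|f_n(a)-\varphi_n^\e(a_n)\|\leq\e$ for all $a\in U\cap Y$ and $n\geq m$. We claim
that every $a\in D^{\bbN}$ satisfies
\begin{equation}\label{E.limsup}
\limsup_n\|r_n\Psi\dg ar_n-\varphi^\e_n(a_n)\|\leq\e.
\end{equation}
Let $S$ be an infinite set along which these norms converge to their upper limit.
Comeager many elements of $D^{\bbN}$ agree with $a$ on an infinite subset of $S$,
so some element of $U\cap Y$ does. Now \eqref{E.limsup} follows from (R2) and (R3).

Compose $\varphi_n^\e$ with a map from $C_{\leq1}$ to $D$ that moves each point by
less than $2^{-n}$. Applying these maps coordinatewise changes $\dg a$ by an
element of $C$, so \eqref{E.limsup} now holds for all $a\in(C_{\leq1})^{\bbN}$.

Write $\varphi_{n,k}$ for $\varphi_n^\e$ with $\e=2^{-k}$. Since $a$ in
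\eqref{E.limsup} is arbitrary,
\[
\limsup_n\sup_c\|\varphi_{n,j}(c)-\varphi_{n,k}(c)\|\leq2^{-j}+2^{-k}.
\]
Choose $0=m_0<m_1<\dots$ such that this supremum is at most $3\cdot2^{-j}$ whenever
$j\leq k$ and $n\geq m_k$. Let $\varphi_n=\varphi_{n,k}$ for $m_k\leq n<m_{k+1}$.
Then $\limsup_n\|r_n\Psi\dg ar_n-\varphi_n(a_n)\|\leq4\cdot2^{-j}$ for all $j$ and
all $a$.
\end{proof}

The next lemma takes the place of Ulam stability. Let $\cV(m,n)$ be the set of all
$v\in N$ such that $v^*v=r_n$, $vv^*=r_m$ and $\pi(v)=\Phi\pi(s_ms_n^*)$. With
$\inf\emptyset=\infty$, put
\[
d(m,n)=\inf_{v\in\cV(m,n)}\ \sup_{c\in C_{\leq1}}
\|v\varphi_n(c)v^*-\varphi_m(c)\|.
\]

\begin{lemma}\label{L.Cauchy}
For every $\e>0$ we have $d(m,n)\leq\e$ for all sufficiently large distinct $m$ and
$n$.
\end{lemma}

\begin{proof}
Otherwise there are pairwise disjoint pairs $\{m_j,n_j\}$ with $d(m_j,n_j)>\e$. Let
$\tau$ interchange $m_j$ and $n_j$ for all $j$ and fix all other numbers. Put
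$x=\Psi(u_\tau)$ and $x_j=r_{m_j}xr_{n_j}$. In this proof $\approx$ means that the
difference tends to $0$ as $j\to\infty$.

By (R5), $xr_{n_j}\approx x_j\approx r_{m_j}x$. Both $x^*x$ and $xx^*$ lift
$\Phi(1)$, so (R2) and (R3) give $x_j^*x_j\approx r_{n_j}$ and
$x_jx_j^*\approx r_{m_j}$. By (R1), $\pi(x_j)=\Phi\pi(s_{m_j}s_{n_j}^*)$ for large
$j$. Thus for large $j$ the element $v_j=x_j(x_j^*x_j)^{-1/2}$, with the inverse
taken in $r_{n_j}Nr_{n_j}$, belongs to $\cV(m_j,n_j)$, and $v_j\approx x_j$.

For such $j$ choose $c_j\in C_{\leq1}$ with
$\|v_j\varphi_{n_j}(c_j)v_j^*-\varphi_{m_j}(c_j)\|>\e$. Let $a_{m_j}=a_{n_j}=c_j$
and let all other $a_n$ be $0$. Then $\dg a$ commutes with $u_\tau$, so
$x\Psi\dg ax^*-\Psi\dg a\in C'$. By Lemma~\ref{L.phi} and (R2),
\[
v_j\varphi_{n_j}(c_j)v_j^*\approx v_j\Psi\dg av_j^*
\approx r_{m_j}x\Psi\dg ax^*r_{m_j}
\approx r_{m_j}\Psi\dg ar_{m_j}\approx\varphi_{m_j}(c_j).
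\]
This contradicts the choice of the $c_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.analytic}]
By Lemma~\ref{L.Cauchy} there are $n(0)<n(1)<\dots$ and $v_j\in\cV(n(j),n(j+1))$
such that
\[
\|v_j\varphi_{n(j+1)}(c)v_j^*-\varphi_{n(j)}(c)\|\leq2^{-j}
\qquad\text{for all }c\in C_{\leq1}.
\]
Let $s=s_{n(0)}$, $r=r_{n(0)}$, $w_0=r$ and $w_{j+1}=w_jv_j$. Then
$w_j\in\cV(n(0),n(j))$, and the maps $\Ad w_j\circ\varphi_{n(j)}$ converge
uniformly to a map $\alpha\colon C_{\leq1}\to rC'r$.

For a bounded sequence $y$ in $M$ let $\Lambda_j(y)=w_j\Psi\dg yw_j^*$. By
(R2)--(R4), the map $y\mapsto(\Lambda_j(y))_j$ induces a unital *-homomorphism from
$\ell_\infty(M)$ to $\ell_\infty(rNr)/c_0(rNr)$. By Lemma~\ref{L.phi} and uniform
convergence,
\begin{equation}\label{E.Lambda}
\Lambda_j(a)-\alpha(a_{n(j)})\to0\qquad\text{for all }a\in(C_{\leq1})^{\bbN}.
\end{equation}
Write $\bar y$ for the constant sequence with value $y$. It follows that
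$\alpha(c)=\lim_j\Lambda_j(\bar c)$ extends $\alpha$ to a *-homomorphism from $C$
to $rC'r$.

\begin{claim}
The *-homomorphism $\alpha\colon C\to rC'r$ is nondegenerate.
\end{claim}

\begin{proof}
Put $e_\infty=1$. For $f$ in the compact space $(\bbN\cup\{\infty\})^{\bbN}$ let
$e_f$ be the sequence $(e_{f(n)})_n$. Define $g_f\in G$ by letting
$g_f(\nu(n,i))=1$ if and only if $i<f(n)$. By \eqref{E.W},
$\dg{e_f}=\frac12W^*(1+\dg{g_f})W$. Hence
\[
\sigma(f)=\tfrac12\Psi(W)^*\bigl(\rho(1)+\rho(g_f)\bigr)\Psi(W)
\]
lifts $\Theta(e_f)$, and $\sigma$ is strictly continuous.

Fix $k\in rC'r$ and $\e>0$. The sets
\[
O_m=\{f\in\bbN^{\bbN}\mid\|w_j\sigma(f)w_j^*k-k\|<\e\text{ for some }j\geq m\}
\]
are open. To see that $O_m$ is dense, extend a given finite sequence of natural
numbers to $f$ by the constant value $\infty$. Then $e_f$ agrees with $\bar1$ on a
cofinite set, so $w_j\sigma(f)w_j^*\to r$ by (R2) and (R3). Fix $j\geq m$ with
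$\|w_j\sigma(f)w_j^*k-k\|<\e$. By continuity, the inequality persists when $\infty$
is replaced by a large enough natural number.

Choose $f\in\bigcap_mO_m$. Then $e_f\in(C_{\leq1})^{\bbN}$, so
$w_j\sigma(f)w_j^*-\alpha(e_{f(n(j))})\to0$ by \eqref{E.Lambda} and (R2). Therefore
$\|\alpha(e_i)k-k\|<2\e$ for some $i$.
\end{proof}

Extend $\alpha$ to $M$ and fix $y\in M_{\leq1}$. Let $(c_j)$ be any sequence in
$C_{\leq1}$, and choose $a\in(C_{\leq1})^{\bbN}$ with $a_{n(j)}=c_j$. We have
$\Lambda_j(\bar y)\Lambda_j(a)-\Lambda_j(\bar ya)\to0$. Applying \eqref{E.Lambda}
to $a$ and to $\bar ya$ gives
\[
\bigl(\Lambda_j(\bar y)-\alpha(y)\bigr)\alpha(c_j)\to0.
\]
By nondegeneracy, $\|z\|=\sup_{c\in C_{\leq1}}\|z\alpha(c)\|$ for all $z\in rNr$.
Since $(c_j)$ was arbitrary, $\Lambda_j(\bar y)\to\alpha(y)$ in norm. But for every
$j$,
\[
\pi\Lambda_j(\bar y)=\Phi\pi\bigl(ss_{n(j)}^*\delta(y)s_{n(j)}s^*\bigr)
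=\Phi\pi(sys^*).
\]
Hence $\pi\alpha(y)=\Phi\pi(sys^*)$.
\end{proof}

\section{Analytic graphs from Todorcevic's axiom}\label{S.TA}

We keep the notation introduced before Theorem~\ref{T.analytic}, but make no
assumption on $\Gamma$.

\begin{prop}\label{P.TA}
TA implies that $\Gamma$ is analytic.
\end{prop}

For $S\subseteq\bbN$ identify $D^S$ with the set of sequences in $D$ that vanish
off $S$. Let $q_S=\Psi\dg{1_S}$, where $1_S$ is the characteristic function of $S$.
A \emph{generic $\e$-approximation on $S$} is a Borel map
$F\colon D^S\to N_{\leq1}$ such that $\|\pi F(a)-\Theta(a)\|\leq\e$ for comeager
many $a\in D^S$. Changing finitely many coordinates of $a\in D^{\bbN}$ does not
change $\Theta(a)$. This has two consequences.
\begin{enumerate}
\item[(G1)] Suppose that a Baire-measurable map, defined on a nonempty basic open
$V\subseteq D^S$, satisfies the above inequality on a comeager subset of $V$. Then
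there is a generic $\e$-approximation on $S$.
\item[(G2)] If there is a generic $\e$-approximation $F$ on $S$, and $S'$ is
infinite with $S'\setminus S$ finite, then there is one on $S'$.
\end{enumerate}
For (G1), make the map Borel by changing it on a meager set, and compose it with
the open map from $D^S$ onto $V$ that overwrites finitely many coordinates. For
(G2), the Kuratowski--Ulam theorem provides $x\in D^{S\setminus S'}$ such that
$a\mapsto F(1_Sa+x)q_{S\cap S'}$ is as required.

\begin{lemma}\label{L.TA}
Assume TA. For every infinite $S\subseteq\bbN$ and $\e>0$ there are an infinite
$T\subseteq S$ and Borel maps $F_i\colon D^T\to N_{\leq1}$, $i\in\bbN$, such that
for comeager many $a\in D^T$ some $i$ satisfies $\|\pi F_i(a)-\Theta(a)\|\leq\e$.
\end{lemma}

\begin{proof}
Identify $S$ with the tree $2^{<\bbN}$. Its maximal branches are infinite subsets
of $S$ with pairwise finite intersections. In the Polish space
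$Z=\mathcal P(\bbN)\times D^{\bbN}\times N_{\leq1}\times N_{\leq1}$ consider
\[
\cX=\{(T,a,q_T,\Psi\dg a)\mid T\text{ is a maximal branch and }a\in D^T\}.
\]
For $x=(T,a,q,b)$ and $x'=(T',a',q',b')$ in $Z$ let
\[
E(x,x')=b(q'-q)-q(b'-b).
\]
Put a pair $\{x,x'\}\subseteq\cX$ into $K_0$ if
\begin{enumerate}
\item[(K1)] $T\neq T'$, and $a$ and $a'$ agree on $T\cap T'$, and
\item[(K2)] $\|E(x,x')\|>\e$ or $\|E(x',x)\|>\e$.
\end{enumerate}
Put all other pairs into $K_1$. Condition (K1) is open because $D$ is discrete and
the finite set $T\cap T'$ is locally constant on pairs of distinct branches.
Condition (K2) is open because the norm is lower semicontinuous.

\begin{claim}
No uncountable subset of $\cX$ is $K_0$-homogeneous.
\end{claim}

\begin{proof}
Suppose $\mathcal H$ is such a set. By (K1) there is $c\in D^{\bbN}$ that agrees
with $a$ on $T$ for every $x=(T,a,q,b)\in\mathcal H$. Then $k_x=b-q\Psi\dg c$ and
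$l_x=b-\Psi\dg cq$ belong to $C'$. For $x$ and $x'$ in $\mathcal H$ we have
$E(x,x')=k_x(q'-q)-q(l_{x'}-l_x)$, and so
\[
\|E(x,x')\|\leq\|k_x-k_{x'}\|+\|k_{x'}q'-k_xq\|+\|l_{x'}-l_x\|.
\]
The triples $(k_x,k_xq,l_x)$ lie in the norm-separable space $(C')^3$. Hence the
right-hand side, which is symmetric in $x$ and $x'$, is less than $\e$ for some
distinct $x,x'\in\mathcal H$. This contradicts (K2).
\end{proof}

By TA, $\cX=\bigcup_i\cX_i$ with each $\cX_i$ being $K_1$-homogeneous. Let $\bfD_i$
be a countable dense subset of $\cX_i$. Fix a maximal branch $T$ that is not the
first coordinate of any point of $\bigcup_i\bfD_i$. For $a\in D^T$ write
$x_a=(T,a,q_T,\Psi\dg a)$. Say that $(T',a',q',b')\in\bfD_i$ \emph{fits} $a$ if $a$
and $a'$ agree on $T\cap T'$. The set of all $a$ fitted by a given point is
nonempty and clopen in $D^T$.

Let $R_i$ be the set of all $(a,b)\in D^T\times N_{\leq1}$ such that $(T,a,q_T,b)$
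is in the closure of the set of points of $\bfD_i$ that fit $a$. Since $\bfD_i$ is
countable, $R_i$ is Borel. If $x_a\in\cX_i$ and $x'\in\bfD_i$ fits $a$, then
$\|E(x_a,x')\|\leq\e$ by homogeneity. Passing to the limit, we obtain
\begin{equation}\label{E.narrow}
\|q_T(b-\Psi\dg a)\|\leq\e\qquad\text{whenever $x_a\in\cX_i$ and }(a,b)\in R_i.
\end{equation}

\begin{claim}\label{C.generic}
For comeager many $a\in D^T$ and all $i$, if $x_a\in\cX_i$ then
$(a,\Psi\dg a)\in R_i$.
\end{claim}

\begin{proof}
Fix $i$ and a member $U$ of a countable base of $Z$. It suffices to show that
\[
L=\{a\in D^T\mid x_a\in\cX_i\cap U\text{ and no point of $\bfD_i\cap U$ fits }a\}
\]
is nowhere dense. Let $a\in L$ and $m\in\bbN$. By density, some
$x'\in\bfD_i\cap U$ has its first two coordinates equal to $T$ and $a$ below $m$.
The set of elements of $D^T$ fitted by $x'$ is nonempty, open, and disjoint from
$L$, and all of its elements agree with $a$ below $m$. Thus every open set that
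meets $L$ has a nonempty open subset disjoint from $L$.
\end{proof}

Let $F_i'$ be a Baire-measurable uniformization of $R_i$, equal to $0$ where the
section is empty. Let $F_i$ be a Borel map that agrees with $q_TF_i'$ on a comeager
set. Since $\pi(q_T\Psi\dg a)=\Theta(a)$ for $a\in D^T$, Claim~\ref{C.generic} and
\eqref{E.narrow} show that these maps are as required.
\end{proof}

The following is a Baire category version of \cite[Proposition~7.7]{Fa}, an
argument credited there to Fremlin's notes.

\begin{lemma}\label{L.diag}
If $T$ and $(F_i)$ satisfy the conclusion of Lemma~\ref{L.TA}, then there is a
generic $2\e$-approximation on some infinite subset of $T$.
\end{lemma}

\begin{proof}
Partition $T$ into infinite sets $T_i$, $i\in\bbN$, and suppose that none of them
carries a generic $2\e$-approximation. Let $Z_i=\prod_{j\geq i}D^{T_j}$, so that
$Z_i=D^{T_i}\times Z_{i+1}$. We shall choose $a^i\in D^{T_i}$, nonempty basic open
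sets $U_i\subseteq Z_i$, and dense $G_\delta$ subsets $Y_i$ of $U_i$. Once $Y_i$ is
chosen we write it as $\bigcap_kO_{i,k}$ with each $O_{i,k}$ open in $Z_i$. Start
with $U_0=Z_0$ and a set $Y_0$ on which the conclusion of Lemma~\ref{L.TA} holds.
The requirements are as follows.
\begin{enumerate}
\item[(i)] $\{a^i\}\times Y_{i+1}\subseteq Y_i$.
\item[(ii)] $\{(a^j,\dots,a^i)\}\times U_{i+1}\subseteq O_{j,k}\cap U_j$ for all
$j,k\leq i$.
\item[(iii)] If $x\in Y_{i+1}$ and $a=(a^0,\dots,a^i,x)$, then
$\|\pi F_i(a)-\Theta(a)\|>\e$.
\end{enumerate}

Suppose $U_i$, $Y_i$ and $a^j$, for $j<i$, have been chosen. By (i), a point of
$Y_i$ has a basic neighborhood $V\times U'\subseteq D^{T_i}\times Z_{i+1}$ such
that
\[
\{(a^j,\dots,a^{i-1})\}\times V\times U'\subseteq O_{j,k}\cap U_j
\qquad\text{for all }j,k\leq i.
\]
For $j=i$ this reads $V\times U'\subseteq O_{i,k}\cap U_i$. Let
$f(a,x)=F_i(a^0,\dots,a^{i-1},a,x)q_{T_i}$. By the Montgomery--Novikov theorem, the
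set
\[
R=\{(a,b)\in V\times N_{\leq1}\mid\|\pi(f(a,x)-b)\|\leq\e
\text{ for comeager many }x\in U'\}
\]
is Borel. If $(a,b)$ and $(a,b')$ belong to $R$ then $\|\pi(b-b')\|\leq2\e$. So if
$(a,\Psi\dg a)\in R$ for comeager many $a\in V$, then a uniformization of $R$ and
(G1) give a generic $2\e$-approximation on $T_i$, contrary to our assumption.

Hence $(a,\Psi\dg a)\notin R$ for nonmeager many $a\in V$. By the Kuratowski--Ulam
theorem we can choose $a^i$ among these so that the section of $Y_i$ at $a^i$ is
comeager in $U'$. The Borel set
\[
\{x\in U'\mid(a^i,x)\in Y_i\text{ and }\|\pi f(a^i,x)-\Theta(a^i)\|>\e\}
\]
is then nonmeager. So it includes a dense $G_\delta$ subset $Y_{i+1}$ of some
nonempty basic open $U_{i+1}\subseteq U'$. Clauses (i) and (ii) hold by
construction. Clause (iii) holds because
$\Theta(a^0,\dots,a^i,x)\pi(q_{T_i})=\Theta(a^i)$.

Let $x^j=(a^j,a^{j+1},\dots)\in Z_j$. By (ii), $x^j$ is a limit of points of the
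clopen set $U_j$, so $x^j\in U_j$ for all $j$. Using (ii) again, with $i\geq j,k$
and $x^{i+1}\in U_{i+1}$, we get $x^j\in O_{j,k}$. Thus $x^j\in Y_j$ for all $j$.
By (iii), $\|\pi F_i(x^0)-\Theta(x^0)\|>\e$ for all $i$. This contradicts
$x^0\in Y_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.TA}]
By Lemmas~\ref{L.TA} and~\ref{L.diag} there are infinite sets
$S_0\supseteq S_1\supseteq\dots$ such that $S_k$ carries a generic
$2^{-k}$-approximation. Let $S$ be infinite with $S\setminus S_k$ finite for all
$k$. By (G2) there are Borel maps $F_k\colon D^S\to N_{\leq1}$ and a dense
$G_\delta$ set $Y\subseteq D^S$ such that $\|\pi F_k(a)-\Theta(a)\|\leq2^{-k}$ for
all $a\in Y$ and all $k$. The set
\[
\Gamma_0=\{(a,b)\in Y\times N_{\leq1}\mid\|\pi(b-F_k(a))\|\leq2^{-k}
\text{ for all }k\}
\]
is Borel. It consists exactly of the pairs in $\Gamma$ whose first coordinate is in
$Y$.

We claim that every $a\in D^S$ equals $x^0-x^1+x^2-x^3$ for some $x^l\in Y$. Write
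$Y=\bigcap_kO_k$ for a decreasing sequence of dense open sets, and define the four
sequences on consecutive finite intervals of $S$. At an even step $k$, extend $x^0$
and $x^1$ by one and the same nonempty finite string, chosen so that all further
extensions of either belong to $O_k$. On the new interval let $x^2$ agree with $a$
and let $x^3$ vanish. At an odd step interchange the roles of $(x^0,x^1)$ and
$(x^2,x^3)$. This proves the claim.

Let $(m_n)$ be the increasing enumeration of $S$ and let $w=\sum_ns_{m_n}s_n^*$. If
$a$ and $c$ are bounded sequences in $C$ with $a_{m_n}-c_n\to0$, then
$w^*\dg aw-\dg c\in C$. For every $c\in(C_{\leq1})^{\bbN}$ there is such an $a$ in
$D^S$. Therefore $(c,b)\in\Gamma$ if and only if there are $(x^l,b^l)\in\Gamma_0$,
for $l<4$, such that
\[
\sum_{l<4}(-1)^lx^l_{m_n}-c_n\to0\qquad\text{and}\qquad
b-\sum_{l<4}(-1)^l\Psi(w)^*b^l\Psi(w)\in C'.
\]
Both conditions are Borel, so $\Gamma$ is analytic.
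\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.hom}]
By Proposition~\ref{P.TA}, Theorem~\ref{T.analytic} applies and gives $s$, $r$ and
$\alpha$. Let $w=\Phi\pi(s)^*$. Then $w^*w=\pi(r)$ and $w\pi\alpha(y)w^*=\Phi\pi(y)$
for all $y\in M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
The nonseparable case was proved in \S\ref{S.nonsep}. If $H$ is separable and TA
holds, then Proposition~\ref{P.TA} and Theorem~\ref{T.analytic} provide the
hypotheses of Lemma~\ref{L.corner}.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{T.main} determines the outer automorphism group of a stable corona,
because of the following.

\begin{prop}
If $\alpha$ is an automorphism of a stable C*-algebra $C$ and $\dot\alpha$ is
inner, then $\alpha$ is implemented by a unitary in $M$.
\end{prop}

\begin{proof}
Choose $v\in M$ such that $\pi(v)$ is a unitary and $\alpha(y)v-vy\in C$ for all
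$y\in M$. Then $v_n=\alpha(s_n)^*vs_n$ belongs to $v+C$. For every permutation
$\tau$ of $\bbN$,
\[
v_n-v_{\tau(n)}=\alpha(s_{\tau(n)})^*\bigl(\alpha(u_\tau)v-vu_\tau\bigr)s_n\to0.
\]
So $(v_n)$ is Cauchy, with a limit $u\in v+C$. For $y\in M$ we have
\[
\alpha(y)v_n-v_ny=\alpha(s_n)^*\bigl(\alpha(\delta(y))v-v\delta(y)\bigr)s_n\to0,
\]
hence $\alpha(y)u=uy$. Thus $u^*u-1$ and $uu^*-1$ are central in $M$ and belong to
$C$. Any such element $z$ satisfies $z=s_n^*zs_n\to0$. So $u$ is a unitary.
\end{proof}

Under the hypotheses of Theorem~\ref{T.main}, the outer automorphism groups of
$A\otimes\cK(H)$ and of its corona are therefore isomorphic. For separable $H$ the
former is isomorphic to the Picard group of $A$ (\cite[\S3]{BGR}).

The map $a\mapsto\dg a$ is continuous from $(C_{\leq1})^{\bbN}$ to $M_{\leq1}$. So
the conclusions of Theorem~\ref{T.hom} and of the separable case of
Theorem~\ref{T.main} hold in ZFC for every $\Phi$ with a Borel graph. For stable
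algebras, this answers the question from \cite{Vi} of whether such isomorphisms
have an algebraic description.

Theorem~\ref{T.hom} does not extend to dimension $2^{\aleph_0}$. If $H$ has this
dimension, then so does its ultrapower by a nonprincipal ultrafilter on $\bbN$. The
orthogonal complement of $H$ in the ultrapower carries a representation of $\cB(H)$
with kernel $\cK(H)$. The sum of $2^{\aleph_0}$ copies of it induces an
endomorphism of the Calkin algebra of $H$ that sends the class of a projection of
rank $\aleph_0$ to the class of a projection of rank $2^{\aleph_0}$. No map of the
form $\Ad w\circ\dot\alpha$ does this. We do not know whether such examples exist
in smaller dimensions.

\begin{problem}
Does TA imply the conclusion of Theorem~\ref{T.hom} for
$C=C'=\cK(\ell_2(\aleph_1))$?
\end{problem}

\end{document}
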